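\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bR}{\mathbb R}\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}\newcommand{\bC}{\mathbb C}
\newcommand{\fg}{\mathfrak g}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}
\newcommand{\hD}{\widehat D}\newcommand{\hm}{\widehat m}
\newcommand{\out}{\mathrm{out}}\newcommand{\rel}{\mathrm{rel}}\newcommand{\id}{\mathrm{id}}
\newtheorem{mainthm}{Theorem}\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lm}{Lemma}[section]
\newtheorem{prp}[lm]{Proposition}
\newtheorem{cy}[lm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[lm]{Definition}
\newtheorem{rem}[lm]{Remark}

\begin{document}
\title{Maurer--Cartan Elements and Symplectic Cohomology with Supports}
\author{Claude}
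\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a Liouville domain in a closed semipositive symplectic manifold $M$. We construct a Maurer--Cartan element $x$ in the intrinsic symplectic cochains of $D$, well defined up to gauge equivalence. For every compact $K\subset D$, the $L_\infty$ algebra of symplectic cochains of $M$ with support $K$ is quasi-isomorphic, over the Novikov ring, to the intrinsic algebra twisted by $x$. Nothing is assumed about boundary depth or the size of $K$, and no divisor is needed. For such $M$ this strengthens Groman's deformation model and proves his divisor deformation conjecture.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{A conceptual overview}
Let $(D,\theta)$ be a Liouville domain in a symplectic manifold $(M,\omega)$. A compact set $K\subset D$ supports two Floer complexes. The ambient complex $SC^*_M(K)$ of \cite{Va} counts curves in $M$, and it is the one that satisfies descent. The intrinsic complex $SC^*_{\hD}(K)$ counts curves in the completion $\hD$, and it is the one that can usually be computed. Local-to-global arguments need to recover the first from the second.

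Groman \cite{G} showed that the two agree to leading order in relative symplectic area. His deformation theorem \cite[Theorem B]{G} goes further when the boundary depth $\beta(K)$ of the intrinsic complex is below a constant depending on the embedding. In that case the ambient complex retracts onto the intrinsic cohomology, equipped with a small differential. A statement about cohomology needs some such hypothesis: over the Novikov field, a disc covering more than half of $\bC P^1$ has zero intrinsic cohomology and nonzero ambient cohomology.

This leaves open what kind of deformation occurs. The \emph{divisor deformation conjecture} \cite[Conjecture 2]{G} proposes an answer when $D$ lies in the complement of a normal crossings divisor representing $[\omega]$. It asserts that the ambient $L_\infty$ algebra is the twist of the intrinsic one by a Maurer--Cartan element, well defined up to gauge equivalence; see also \cite[\S1.3]{G2}. We prove this for closed semipositive $M$. Neither the divisor nor the boundary depth turns out to play a role.

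\subsection{Main results}
Throughout, $M^{2n}$ is closed, connected and semipositive: no spherical class has $\omega>0$ and $3-n\le c_1<0$. This includes the monotone and Calabi--Yau cases, and every $M$ of dimension at most six. The form $\theta$ is defined on a neighborhood of $D$. We work over the Novikov ring $\Lambda_{\ge0}$ with real coefficients.

We write $\fg_M(K)$ and $\fg_{\hD}(K)$ for the ambient and intrinsic $L_\infty$ algebras. They are defined in \S\ref{secOps} by the popsicle method of \cite{AS,BES1}.

\begin{mainthm}[Maurer--Cartan deformation]\label{thmA}
There are a constant $\hbar>0$ and a Maurer--Cartan element $x\in T^\hbar\fg_{\hD}(D)$ with the following properties. We write $x$ also for its restrictions.
\begin{enumerate}
\item \emph{Deformation model.} For every compact $K\subset D$ there is an $L_\infty$ morphism
\[
\Psi_K\colon\fg_{\hD}(K)^x\longrightarrow\fg_M(K)
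\]
whose linear term is a chain homotopy equivalence over $\Lambda_{\ge0}$.
\item \emph{Naturality.} For any finite chain $K_l\subset\dots\subset K_1\subset D$ the models can be chosen so that the restriction maps are inclusions of $L_\infty$ subalgebras, and the morphisms $\Psi$ commute with them strictly.
\item \emph{Grading.} If $c_1(M)=0$ and a grading is fixed, $x$ has degree $2$.
\end{enumerate}
\end{mainthm}

The theorem also holds with rational coefficients (Remark \ref{remQ}). Since it holds over $\Lambda_{\ge0}$, it determines the torsion of $SH^*_M(K)$ as well. When $\beta(K)<\hbar$, the perturbation argument of \cite[\S6.2]{G} applies to $\ell_1^x-\ell_1$ and returns a model on the intrinsic cohomology as in \cite[Theorem B]{G}, with our $\hbar$.

\begin{mainthm}[Invariance]\label{thmB}
The gauge class of $x$ depends only on $(M,D,\theta)$. Precisely, the algebras $\fg_{\hD}(D)$ obtained from any two sets of choices are joined by a zigzag of strict quasi-isomorphisms given by continuation, under which the elements $x$ correspond up to gauge equivalence.
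\end{mainthm}

One element controls the whole deformation, so there are simple criteria for the deformation to be trivial.

\begin{maincor}[Locality]\label{corC}
There is an $L_\infty$ quasi-isomorphism $\fg_{\hD}(K)\to\fg_M(K)$ over $\Lambda_{\ge0}$ in each of the following cases.
\begin{enumerate}
\item The class $[\omega,\theta]\in H^2(M,D;\bR)$ vanishes on all discs with boundary in $D$. Here $K\subset D$ is arbitrary.
\item $c_1(M)=0$, $\beta(K)<\hbar$, and $SH^2_{\hD,\theta}(K;\bQ)=0$.
\end{enumerate}
\end{maincor}

The skeleton of $D$ has boundary depth zero and intrinsic cohomology $SH^*(D)$, by \cite[Lemma 5.6]{G} and its proof. So (2) applies to it whenever $c_1(M)=0$ and $SH^2(D;\bQ)=0$. An example is any Lagrangian sphere of dimension $n\ge3$ in a Calabi--Yau manifold, since $SH^2(T^*S^n)=H_{n-2}(\mathcal LS^n)=0$ by Viterbo's theorem.

\begin{rem}
We do not treat noncompact $M$, the product or the BV operator, all of which are considered in \cite{G}. We assume semipositivity in order to use classical transversality; beyond that range the results of \cite{G} rest on an unproved locality property of virtual counts. We do not identify $x$ with the SFT element of \cite[Conjecture 1]{G}, and we do not compare our $L_\infty$ structures with the operadic ones of \cite{AGV}.
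\end{rem}

\subsection{Earlier work}
The closest result is that of Borman, El Alami and Sheridan \cite{BES2}. For monotone $M$ and a simple crossings divisor supporting the anticanonical class, they construct a Maurer--Cartan element on the complement. Under a bound on the coefficients of the divisor they identify the twisted cohomology with $QH^*(M)$ as a module, as conjectured in \cite{BSV}. The case of a smooth anticanonical divisor is also treated in \cite{PS}, and the leading term for Liouville subdomains in the monotone setting in \cite{To}. For index bounded domains, the filtration by relative area appears in \cite{Sun}, and a locality theorem in aspherical manifolds in \cite{DGPZ}.

We use several ideas from this literature. Marked points of weight zero carrying sprinkles come from \cite{BES2}. That the derivative of the Floer differential in the Novikov variable is homotopic to the bracket with a Kodaira--Spencer class is due to Seidel \cite{Se3,Se4}. Our positivity estimate is a form of the integrated maximum principle of \cite{AS}. The division into local and exterior orbits, and the removal of the latter by homological perturbation, follow \cite{G}.

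\subsection{Proof overview}
Choose a real cycle $V\subset M\setminus D$ dual to $[\omega,\theta]$. It need not be symplectic or embedded. Weighting each curve $u$ by an extra factor $q^{u\cdot V}$ gives a family $Q$ of $L_\infty$ structures. Curves with one marked point on $V$ give a vector field $\eta$, with a constant term, such that
\[
q\partial_qQ+[\eta,Q]=0 .
\]
The main geometric step is an energy estimate which is uniform in the number of inputs. It shows that, once the exterior generators are removed, $Q$ extends to $q=0$, where it is the intrinsic structure, and $\eta$ vanishes there. It also shows that $\eta$ is divisible by $T^\hbar$. We can therefore integrate $\eta$ from $q=0$ to $q=1$. The resulting change of coordinates identifies the ambient and intrinsic structures but moves the origin, and the image of the origin is $x$. The intrinsic differential is never inverted, which is why boundary depth does not appear.

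\subsection{Organization of the paper}
Section \ref{secBasics} fixes conventions. Section \ref{secData} constructs the Floer data and proves the estimates. Section \ref{secOps} defines $Q$ and $\eta$, and Section \ref{secHPL} removes the exterior generators. Section \ref{secMC} proves the main results.

\section{Basics}\label{secBasics}

\subsection{Notation and conventions}
Our Floer conventions are those of \cite[\S2]{G}. Thus $\omega(X_H,\cdot)=dH$, inputs are at $s=-\infty$, and a solution is weighted by $T^E$, where $E$ is its topological energy. The complex $SC^*_M(K)$ is the $T$-adically completed telescope of Floer complexes of Hamiltonians which are negative on $K$ and increase to $0$ on $K$ and to $\infty$ elsewhere. Gradings are by $\bZ/2$, or by $\bZ$ when $c_1(M)=0$ and a grading is fixed. Completions are degreewise.

Let $r$ be the Liouville coordinate, with $r=1$ on $\partial D$, so that $\theta(X_r)=-r$. We say that $J$ is of \emph{contact type} where $dr\circ J=-\theta$.

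\subsection{$L_\infty$ algebras}
A \emph{formal map} between complete graded modules is a sequence of graded symmetric $k$-linear maps $\Phi_k$, $k\ge0$. We write it as $\Phi(y)=\sum_k\Phi_k(y,\dots,y)/k!$, for a formal even variable $y$. A \emph{vector field} on $\fg$ is a formal map $\zeta\colon\fg\to\fg$. It acts on formal maps by differentiation, $\zeta\Phi=D\Phi\cdot\zeta$, and brackets are graded commutators of these derivations.

An $L_\infty$ structure is an odd vector field $Q$ with $Q(0)=0$ and $[Q,Q]=0$. Its components are written $\ell_k$, and in the graded case they have degree $3-2k$. A morphism is an even formal map with $\Psi(0)=0$ and $Q\Psi=Q'\circ\Psi$.

A \emph{Maurer--Cartan element} is an even element $x$ of positive valuation with $Q(x)=0$. The twist $\fg^x$ carries the structure $Q(x+\cdot)$, with components $\ell^x_k$. Gauge equivalence is generated by paths with $\dot x=\ell_1^x(z)$, where $z$ is odd of positive valuation. Paths are polynomial in time modulo each power of $T$.

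\subsection{Popsicles}\label{ssPops}
Fix a finite set $S$ of \emph{colours}. One colour suffices for a single set $K$; several are used for restriction maps and for comparing choices. For $w\in\bN^S$ put $|w|=\sum w_c$, and write $w>w'$ if $w-w'\in\bN^S\setminus0$.

A \emph{popsicle} consists of distinct points $z_1,\dots,z_k\in\bC$, $k\ge1$, with weights $w_i\in\bN^S$, and a finite set $F$ of \emph{sprinkles}. Each sprinkle has a colour, an index $i$ (its \emph{stick}), and a height in $\bR_{>0}$. We divide by the maps $z\mapsto az+b$ with $a>0$, which multiply heights by $a$. The output weight $w_0$ is $\sum w_i$ plus, for each sprinkle, the basis vector of its colour.

At most one $w_i$ is zero. Such a point is called the \emph{marked point}, and it is \emph{bare} if its stick has no sprinkle. The surface $\Sigma$ is $\bC$ with the other $z_i$ removed.

A popsicle is stable if $k\ge2$ or $F\ne\varnothing$. The stable popsicles of a given type form a manifold of dimension $2k-3+|F|$. It compactifies to a manifold with corners, and there are consistent symmetric choices of cylindrical ends $z=\mathrm{const}+\exp(2\pi(s+it))$; see \cite[\S\S2, 6]{AS} and \cite[\S\S2.4--2.5]{BES1}. Colours and weights are only labels here.

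On a face of codimension one, some of the points and some of the sprinkles on their sticks form a first component. Its output is an input of a second component. The remaining sprinkles of those sticks lie on the stick of this new input.

If the marked point is bare, all choices on $\Sigma$ are pulled back by forgetting it. If a cylinder without sprinkles remains, they are translation invariant.

\section{Admissible data and positivity of relative energy}\label{secData}

\subsection{Frames and Hamiltonians}
\begin{df}
A \emph{frame} consists of:
\begin{enumerate}
\item a domain $W=D\cup\{1\le r\le\rho\}$, $\rho>1$, near which $\theta$ is defined;
\item an open set $U$ with $\overline U\cap W=\varnothing$ such that $H^2_c(U;\bR)\to H^2(M,W;\bR)$ is an isomorphism;
\item a finite nonempty set $\cF$ of Morse functions on $M$ with no critical points in $\overline U$;
\item a generic compatible $J$ which is of contact type near $\partial W$.
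\end{enumerate}
In \S\ref{ssInv} we also allow a generic path $J_\tau$, $\tau\in[0,1]$, in (4). Elsewhere $\tau$ can be ignored.
\end{df}

Frames exist. Take for $U$ the complement of a slightly larger copy of $W$ and of small disjoint balls around the remaining critical points. Fix a metric with $|v|^2\le\omega(v,J_\tau v)$ for all $\tau$. Fix closed forms $\xi_j$, supported in a compact set $U_0\subset U$, whose classes are integral and form a basis of $H^2(M,W;\bR)$.

\begin{lm}\label{lmLoop}
There are $\sigma_*,c_*>0$ such that for $f\in\cF$, $|\sigma|\le\sigma_*$, and every loop $\gamma\colon\bR/\bZ\to M$ meeting $U_0$,
\[
\int_{\gamma^{-1}(U)}|\dot\gamma-\sigma X_f|^2\,dt\ge c_*\sigma^2 .
\]
\end{lm}
\begin{proof}
By compactness there are $\delta>0$ and $C\ge1$ such that the $\delta$-ball about any point of $U_0$ lies in $U$ and carries a function $g$ with $dg(X_f)\ge1$ and $|dg|\le C$. Take such a ball centred on $\gamma$. If $\gamma$ stays in it, then $\int dg(\dot\gamma)\,dt=0$ gives $|\sigma|\le C\int|\dot\gamma-\sigma X_f|\,dt$. Otherwise $\gamma$ has an arc of length $\delta$ in the ball. Over this arc $\int|\dot\gamma-\sigma X_f|\,dt\ge\delta-|\sigma|\max|X_f|\ge|\sigma|$ for small $\sigma$. Now apply Cauchy--Schwarz.
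\end{proof}

Let $L=\max_{f\in\cF}\max_M|X_f|^2/c_*$, let $L'\ge1$ bound the norms of the $\xi_j$, and put
\[
\hbar=\frac1{4L'(1+L)} .
\]
Let $\cC$ be the convex cone of smooth functions $P\ge0$ on $M$ which are constant near $\overline U$ and for which there is a constant $A_P\ge0$ with
\[
P=A_P(r+1)\ \text{ near }\partial W,\qquad P\ge2A_P\ \text{ outside }W .
\]
Choose $H\in\cC$ with $A_H>0$. For each colour choose $H^c\in H+\cC$ with zero set $K_c\subset D$, the sets $K_c$ being totally ordered by inclusion. For $w\ne0$ put
\[
G_w=\sum_cw_cH^c+p_w,\qquad A_w=\sum_cw_cA_{H^c},\qquad H_w=|w|G_w-\epsilon_w .
\]
Here $p_w$ is a time-dependent function, and the constants $\epsilon_w>0$ are defined for all $w\in\bN^S$, including $w=0$. We require:
\begin{itemize}
\item[(H1)] $\epsilon_0\le\min(\hbar,A_H)$, and $\epsilon_w\le\epsilon_{w'}/2$ whenever $w>w'$.
\item[(H2)] No $|w|A_w$ is a Reeb period of $\partial D$.
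\item[(H3)] $|w||p_w|<\epsilon_w/3$, and $p_w=0$ near $\partial W$. Near $\overline U$ we have $|w|p_w=\sigma f$ for some $f\in\cF$ and $0<\sigma\le\sigma_*$.
\item[(H4)] $H_w$ is nondegenerate, and its orbits miss $\overline U\cup\partial W$.
\end{itemize}
The periods have measure zero, so (H2) holds after a generic scaling. For (H3) and (H4), cut off $\sigma f/|w|$ with $\sigma$ small, and then add a much smaller generic perturbation away from $\overline U\cup\partial W$.

The $H_w$ increase with $w$. As all $w_c\to\infty$ they tend to $0$ from below on $\bigcap K_c$, and to $\infty$ elsewhere. An orbit is \emph{local} if it lies in $W$, and \emph{exterior} otherwise.

\subsection{Admissible data}
A \emph{datum} on $\Sigma$ consists of a one-form $\alpha$, a family $G_z\in C^\infty(M)$ for $z\in\Sigma$, and a function $\tau\colon\Sigma\to[0,1]$. A \emph{solution} is a finite energy map $u\colon\Sigma\to M$ for which
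\[
Y=du-X_G\otimes\alpha
\]
is complex linear with respect to $J_{\tau(z)}$. We write $\omega(Y)$ for the nonnegative two-form $\omega(Y\cdot,Y\cdot)$. Squared norms of one-forms on $\Sigma$ are also regarded as two-forms, so that $|Y|^2\le2\omega(Y)$. With $R=d_\Sigma(G\alpha)$ we have
\begin{equation}\label{eqEnergy}
u^*\omega+d(G(u)\alpha)=\omega(Y)+R(u).
\end{equation}

\begin{df}\label{dfAdm}
A datum on a stable popsicle without a bare marked point is \emph{admissible} if the following hold, locally uniformly in families.
\begin{itemize}
\item[(A1)] $d\alpha\ge0$. Near a puncture of weight $w$ we have $\alpha=|w|dt$, $G=G_w$, and $\tau$ equals a fixed value $\tau_w\in\{0,1\}$.
\item[(A2)] There is a function $A$ on $\Sigma$ with $d(A\alpha)\ge0$ such that $G_z-A(z)(r+1)$ vanishes to infinite order along $\partial W$.
\item[(A3)] $R^{\out}:=R-d(A\alpha)$ is nonnegative outside $W$. The negative part of $R$ satisfies
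\[
\int_\Sigma\max_WR_-\le\sum_{i\ge1}\epsilon_{w_i}-\epsilon_{w_0}.
\]
\item[(A4)] There is a \emph{thin part} of $\Sigma$, a finite disjoint union of round annuli which contains the ends. On each annulus, $X_G\otimes\alpha=\sigma(s)X_f\otimes dt$ over $U$, for some $f\in\cF$ and $|\sigma(s)|\le\sigma_*$. Off the thin part, $|X_G\otimes\alpha|^2\le R^{\out}$ over $U$.
\item[(A5)] The integral inequality in (A3) is strict. On some nonempty open set $\Sigma^\circ$ off the thin part, $\alpha\ne0$, $d(A\alpha)>0$, $R^{\out}>0$ over $\overline{M\setminus W}$, and $|X_G\otimes\alpha|^2<R^{\out}$ over $\overline U$.
\end{itemize}
\end{df}
The translation invariant datum on a cylinder satisfies (A1)--(A4), with $R=0$.

\begin{lm}\label{lmExist}
There are consistent choices of admissible data which are invariant under relabelling points and sprinkles. Choices already made for disjoint subsets of the colours can be kept.
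\end{lm}
\begin{proof}
The possible $\alpha$ and $\tau$ form nonempty convex sets, so we choose them first, by induction on dimension. On cylinders with one sprinkle we take $\alpha=a(s)dt$.

Given $\alpha$, we describe a \emph{standard} $G$. Put
\[
G'=G_{w_0}-p_{w_0}-\tfrac23H\in\cC,\qquad G''=G'+\tfrac13H .
\]
Let $G=G'$ away from the ends, so that $R=G'd\alpha$ there. Far out on the $i$th input end, interpolate linearly from $G_{w_i}$ to $G'$ with a nondecreasing cutoff $\chi(s)$. Far out on the output end, interpolate from $G'$ to $G''$ and then from $G''$ to $G_{w_0}$.

Since $w_0>w_i$, each increment has the form $P$ or $P\pm p_w$ with $P\in\frac13H+\cC$. On the corresponding annulus, $R$ is the increment times $|w|\chi'\,ds\wedge dt$. Outside $W$ we have $P-A_P\ge A_H/3>|p_w|$. This gives (A2) and $R^{\out}\ge0$. By (H1), $\epsilon_{w_0}\le\frac12\sum_{i\ge1}\epsilon_{w_i}$. Hence
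\[
\int_\Sigma\max_WR_-<\tfrac13\Bigl(\epsilon_{w_0}+\sum_{i\ge1}\epsilon_{w_i}\Bigr)\le\sum_{i\ge1}\epsilon_{w_i}-\epsilon_{w_0}.
\]
The thin part consists of the portions of the ends on which some $p_w$ occurs. Elsewhere $X_G=0$ over $U$, so (A4) holds. Condition (A5) holds on an annulus where $G$ passes from $G'$ to $G''$.

Now argue by induction on dimension. Near the boundary of the parameter space, gluing gives admissible data, because the bound in (A3) is additive and ends glue to thin annuli. For fixed $\alpha$ and thin part the conditions are convex in $G$, so the gluing charts can be patched.

To extend inwards, take $\lambda G^{\rm glued}+(1-\lambda)G^{\rm std}$, where $\lambda$ is a cutoff function on the parameter space. We place the interpolations of $G^{\rm std}$ inside the thin ends of $G^{\rm glued}$. Since $\sigma=0$ is allowed, $G^{\rm std}$ then satisfies (A4) also for the thin part of $G^{\rm glued}$. So the combination is admissible for $\lambda>0$. For $\lambda$ near $0$, condition (A5) holds on the annulus supplied by $G^{\rm std}$, which we delete from the thin part. All these choices can be made symmetrically.
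\end{proof}

\subsection{Positivity of relative energy}
For an orbit $\gamma$ of $H_w$, put $b(\gamma)=-\int_\gamma\theta$ if $\gamma$ is local, and $b(\gamma)=|w|\int(G_w(\gamma)-A_w)\,dt$ if it is exterior. For a solution $u$ with inputs $\gamma_i$ and output $\gamma_0$, define
\begin{align*}
E(u)&=\int u^*\omega+\int H_{w_0}(\gamma_0)\,dt-\sum_i\int H_{w_i}(\gamma_i)\,dt,\\
E^{\rel}(u)&=\int u^*\omega+b(\gamma_0)-\sum_ib(\gamma_i),\\
E^{\out}(u)&=\int_{u^{-1}(M\setminus W)}\bigl(\omega(Y)+R^{\out}(u)\bigr)\ \ge0 .
\end{align*}
The constants below do not depend on the number of inputs or on the weights.

\begin{prp}\label{prpPos}
Let $u$ be a Floer trajectory or a solution for an admissible datum.
\begin{enumerate}
\item $E(u)\ge E^{\out}(u)$ if there is no marked point, and $E(u)\ge E^{\out}(u)-\epsilon_0$ in general.
\item $E^{\rel}(u)\ge E^{\out}(u)$.
\item If $E^{\out}(u)=0$ and the output is local, then $u$ lies in $W$.
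\item $2\hbar\,\bigl|\int u^*\xi_j\bigr|\le E^{\out}(u)$ for every $j$.
\item If the domain is a cylinder with at least one sprinkle and no marked point, and both ends are exterior, then $E(u)\ge A_H$.
\end{enumerate}
\end{prp}
\begin{proof}
(1) By \eqref{eqEnergy}, $E(u)=\int(\omega(Y)+R(u))+\sum\epsilon_{w_i}-\epsilon_{w_0}$, where the sum omits the marked point. Now use (A3) and $R\ge R^{\out}$.

(2) Put $\Theta=u^*\omega+d((G(u)-A)\alpha)=\omega(Y)+R^{\out}(u)$. On the preimage of a neighborhood of $W$ we have $\Theta=d\mu$, where
\[
\mu=u^*\theta+(G(u)-A)\alpha .
\]
Let $\phi$ be $0$ on $W$, a nondecreasing function of $r$ with $\phi'\le2/\delta$ for $\rho\le r\le\rho+\delta$, and $1$ further out. For small $\delta$, Stokes' theorem gives
\[
E^{\rel}(u)=\int\bigl(\Theta-d((1-\phi(u))\mu)\bigr)=\int\phi(u)\Theta+\int\phi'(u)\,d(r\circ u)\wedge\mu .
\]
The first term tends to $E^{\out}(u)$ as $\delta\to0$. The second integrand vanishes outside $\{\rho<r\circ u<\rho+\delta\}$. These sets lie in a fixed compact part of $\Sigma$, and their areas tend to zero. On them, (A2) and $\theta(X_r)=-r$ give
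\[
d(r\circ u)=dr(Y)+O(\delta),\qquad\mu=\theta(Y)+O(\delta).
\]
For $v=Y(\partial_s)$, the contact type condition gives
\[
(dr(Y)\wedge\theta(Y))(\partial_s,\partial_t)=dr(v)^2+\theta(v)^2\ge0 .
\]
So the second integrand is bounded below independently of $\delta$, and the lower limit of its integral is nonnegative.

(3) On the open set $u^{-1}(M\setminus W)$ we have $du=X_G\otimes\alpha$. Since $X_G$ is tangent to $\partial W$, uniqueness for ordinary differential equations shows that no path in this set reaches $u^{-1}(\partial W)$. The set is therefore empty or all of $\Sigma$, and the output is local.

(4) We have $|u^*\xi_j|\le L'(|Y|^2+|X_G\otimes\alpha|^2)$ on $u^{-1}(U_0)$, and $u^*\xi_j=0$ elsewhere. Apply Lemma \ref{lmLoop} to each circle of the thin part whose image meets $U_0$, and use (A4) off the thin part. This gives
\[
\int_{u^{-1}(U_0)}|X_G\otimes\alpha|^2\le\int_{u^{-1}(U)}\bigl(L|Y|^2+R^{\out}(u)\bigr).
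\]
Hence $|\int u^*\xi_j|\le2L'(1+L)E^{\out}(u)$.

(5) Here $E(u)-E^{\rel}(u)=|w_0|A_{w_0}-|w_1|A_{w_1}+\epsilon_{w_1}-\epsilon_{w_0}\ge A_H$. Apply (2).
\end{proof}

An \emph{excursion} is a rooted tree of solutions with matching asymptotics and at most one marked point. We require the root and leaf orbits to be local, and the orbits on interior edges to be exterior. There may be no leaves. The energies of an excursion are the sums over its vertices. Its curves glue to a class in $H_2(M,W;\bZ)$, and $E^{\rel}$ is the value of $[\omega,\theta]$ on this class.

\begin{cy}\label{cyDich}
An excursion is either a single curve in $W$, or it has $E^{\rel}\ge2\hbar$ and $E\ge\hbar$.
\end{cy}
\begin{proof}
Suppose $E^{\rel}=0$. By (2) and (3) the curve at the root lies in $W$. Its inputs are then local, so it is the only vertex. Suppose $E^{\rel}\ne0$. Then the class is not torsion, so some $\xi_j$ takes a nonzero integer value on it. By (4), $E^{\out}\ge2\hbar$. Now use (1), (2) and $\epsilon_0\le\hbar$.
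\end{proof}

\section{The $L_\infty$ structure and its derivative}\label{secOps}

\subsection{Regularity}
Choose a generic smooth singular $(2n-2)$-cycle $V$ in $U$, with real coefficients, which is Poincar\'e dual to $[\omega,\theta]$. All orbits miss $\overline U$, so $N(u)=u\cdot V$ is defined and does not depend on the choice of $V$. On an excursion, $N=E^{\rel}$.

Let $\cV$ be a finite-dimensional complex of generic smooth chains in $U$ which contains $V$, graded by codimension. Until \S\ref{ssInv} one can take $\cV=\bR V$. We constrain the marked point to map to a simplex of a chain in $\cV$, and count with the coefficient of that simplex.

\begin{lm}\label{lmReg}
The choices in Lemma \ref{lmExist} can be made so that all spaces of solutions are regular, and no sphere bubbles occur in those of dimension at most one.
\end{lm}
\begin{proof}
This is the usual argument in the semipositive case, as in \cite{HS} and \cite[Chapters 6, 12]{MS}. We check that our restrictions leave enough perturbations.

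A nonconstant holomorphic sphere cannot stay in an exact neighborhood of $W$. So for generic $J$, or a generic path, simple chains of spheres are regular, and no sphere has negative Chern number. Floer trajectories are made regular by perturbing $p_w$ near its orbits, as in \cite{FHS,HS}. This suffices because each trajectory has a half-cylinder there, and a cokernel element vanishing on it vanishes identically.

On a stable popsicle, perturb $G$ over $\Sigma^\circ$ by functions which vanish to infinite order along $\partial W$ and along the boundary of the parameter space. By (A5), small perturbations are admissible. They kill the cokernel unless $u(\Sigma^\circ)\subset\partial W$. In that case $dr(Y)=0$ on $\Sigma^\circ$, hence $\theta(Y)=0$ by complex linearity. Then $u^*\theta=-\rho A\alpha$, and $\omega(Y)=u^*\omega=-\rho\,d(A\alpha)<0$, which is absurd. Symmetry is no obstacle: permutations of the points act freely on the parameter space, and permutations of the sprinkles on a stick act trivially on $\Sigma$.

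By unique continuation, the same perturbations make evaluation at any point submersive. Taking $\tau$ generic as well, we can make $(\tau(z),u(z))$ transverse to the evaluation maps of all simple chains of spheres, with or without a constraint. We arrange the same for the orbits.

Bubbles of total Chern number $c$ lower the dimension of the main part by $2c$. If $c=0$, the main part must meet the spheres of Chern number zero, which sweep out a set of codimension four. If a constraint of codimension $j$ is met on a bubble, it is replaced by the condition of lying on a simple chain of Chern number $c'\le c$ through the simplex. That condition has codimension at least $j+2-2c'$. In every case at least two dimensions are lost.
\end{proof}

A frame, together with Hamiltonians, a cycle $V$ and regular data, is called a \emph{system}.

\subsection{The operations}
Let $\cR$ be the $T$-adic completion of the group ring $\Lambda_{\ge0}[q^{\bR}]$. Let $CF$ be the completed sum of the complexes $CF^*(H_w;\cR)$, $w\ne0$. Let $\cE$ be the exterior algebra on variables $e_c$, $c\in S$, of degree $-1$, with monomials $e_F$ for $F\subset S$. Put
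\[
\fg_q=\cE\otimes CF,\qquad\partial=\sum_c\partial/\partial e_c .
\]
Counting rigid solutions whose $i$th stick has one sprinkle of each colour in $F_i$ defines
\[
m_k(e_{F_1}\gamma_1,\dots,e_{F_k}\gamma_k)=\sum_u\pm T^{E(u)}q^{N(u)}\gamma_0 .
\]
For $k=1$ and no sprinkles we use the Floer differential. The sums converge by Gromov compactness, and they have coefficients in $\cR$ by Proposition \ref{prpPos}(1).

One of the $\gamma_i$ may be replaced by an element of $\cV$, using a marked point. The coefficients then lie in $T^{-\epsilon_0}\cR$. On $\cV$ itself, $m_1$ is the boundary operator.

The signs are fixed as follows. Before dividing by the affine group, the parameter space is $\mathrm{Conf}_k(\bC)\times\bR_{>0}^F$. Give the first factor and the translations their complex orientations. Identify $e_{F_i}$ with an orientation of the corresponding heights, and use the coorientation of a simplex as its orientation line. The only line left over is that of the dilations. So $m$ is an odd, graded symmetric formal map.

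Regard $y\in\fg_q$ as a $CF$-valued polynomial $y(e)$ in the odd variables, and define
\[
\hm(y)(e)=m\bigl(y(e+\cdot)\bigr),\qquad Q=\hm-\partial .
\]
Explicitly, with Koszul signs,
\[
\hm_k(e_{F_1}\gamma_1,\dots,e_{F_k}\gamma_k)=\sum_{F_i=F_i'\sqcup F_i''}\pm\,e_{F_1''}\cdots e_{F_k''}\;m_k(e_{F_1'}\gamma_1,\dots,e_{F_k'}\gamma_k).
\]
For $v\in\cE\otimes\cV$, let $\eta_v(y)$ be the $\fg_q$-component of the part of $\hm(y+v)$ which is linear in $v$. This is a vector field on $\fg_q$, possibly with a constant term. Write $d=\hm_1-\partial$ on $\cE\otimes\cV$.

\begin{prp}\label{prpRel}
We have
\[
[Q,Q]=0,\qquad[Q,\eta_v]=\pm\eta_{dv},\qquad\eta_V=q\partial_qQ,
\]
where the sign depends only on the parity of $v$.
\end{prp}
\begin{proof}
Work on $\cE\otimes(CF\oplus\cV)$, to first order in $\cV$. The vector field $\hm$ commutes with translations in $e$. So $[\hm,\partial]=0$, and the square of $\hm$ is determined by its value at $e=0$, which is $Dm\cdot\hm$.

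The terms of $Dm\cdot\hm$ count the ends of the one-dimensional spaces of solutions. These ends are broken trajectories, faces of simplices, and the faces described in \S\ref{ssPops}, where $F_i''$ records the sprinkles left on the second component. The only ends missing from the formula are those where two sprinkles of one colour lie on the stick of the node. Exchanging those sprinkles preserves the datum and reverses the orientation, so these ends contribute zero, as in \cite{AS}.

As to signs, consider the gluing map before dividing by dilations. It preserves the complex orientations and only reorders the heights, which produces the Koszul sign above. The dilations of the two components are traded for the total dilation and the normal to the face, with the same sign for every face. Hence $Dm\cdot\hm=0$. The terms of order zero and one in $\cV$ give the first two identities.

Data with a bare marked point are pulled back. So a rigid solution with such a point on $V$ is an unmarked rigid solution $u$, together with an intersection point of $u$ and $V$. Trivial cylinders miss $V$. The signed count is $N(u)$ times that of $u$, which is the third identity.
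\end{proof}

Fix a colour $c$. Since $d(e_cV)=-V$, one of the two even vector fields $\eta=\pm\eta_{e_cV}$ satisfies
\begin{equation}\label{eqKS}
q\partial_qQ+[\eta,Q]=0 .
\end{equation}

\subsection{The ambient and intrinsic algebras}\label{ssModels}
Let $K=\bigcap K_c$. We define $\fg_M(K)$ to be $(\fg_q,Q)$ at $q=1$.

To define $\fg_{\hD}(K)$, restrict the data to $W$. Extend them to $\hD$ by $G=A(z)(r+1)$, with $J$ of contact type and cylindrical at infinity. All orbits are now local, and $E^{\rel}=0$ by Stokes' theorem. The proofs of Proposition \ref{prpPos}(2),(3) apply and show that all solutions lie in $W$. The same construction therefore gives an $L_\infty$ structure $Q^0$ on the span of the local orbits, and it counts exactly the ambient solutions contained in $W$.

A subset $S'\subset S$ gives strict subalgebras of both algebras, spanned by the $e_F\gamma$ which involve only colours in $S'$.

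\begin{lm}\label{lmTel}
The underlying complexes are models for $SC^*_M(K)$ and $SC^*_{\hD}(K)$. The inclusion associated with $S'\subset S$ induces the usual restriction map on cohomology modulo each $T^\lambda$. It is a quasi-isomorphism if $\bigcap_{c\in S'}K_c=K$.
\end{lm}
\begin{proof}
For one colour, $\ell_1$ is the telescope differential. Up to constants depending on $s$, its continuation data are paths $H_{s,t}$ with $\iint\min\partial_sH\ge0$, by (A3). This condition is convex, holds for monotone paths, and implies $E\ge0$. So the continuation maps are homotopic over $\Lambda_{\ge0}$ to monotone ones, and the telescopes are isomorphic.

In general, work modulo $T^\lambda$ and filter by the degree in $e$. The first page is the Koszul complex of the commuting operators $\kappa_c-1$ on $\bigoplus_wHF^*(H_w;\Lambda_{\ge0}/T^\lambda)$, where $\kappa_c$ is continuation. They form a regular sequence, since $\kappa_c$ raises $w_c$ and preserves the other weights. So the cohomology is $\varinjlim_wHF^*(H_w;\Lambda_{\ge0}/T^\lambda)$, and the inclusions induce the natural maps of colimits.

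If $S'$ defines the same set $K$, its Hamiltonians are cofinal. The cone of the inclusion is then acyclic modulo $T$. Being complete and torsion free, it is acyclic. This applies in particular to a single colour with $K_c=K$.
\end{proof}

These inclusions are our restriction maps.

\section{Homological perturbation}\label{secHPL}

Write $\fg_q=I\oplus O$ for the decomposition into local and exterior orbits, with projections $\pi_I$ and $\pi_O$. Let $h$ be zero on $I$. On $\cE\otimes\gamma$, for $\gamma$ exterior of weight $w$, let $h$ be multiplication by $\sum_cw_ce_c/|w|$. Then
\[
h^2=0,\qquad\partial h+h\partial=\pi_O .
\]
The Floer differential preserves weights, so its block $O\to O$ anticommutes with $h$ and contributes nothing to $h\hm_1h$. The other terms of $\hm_1$ from $O$ to $O$ are divisible by $T^{A_H}$, by Proposition \ref{prpPos}(5). So $1-h\hm_1$ is inverted by a convergent geometric series. Solving arity by arity, we get a unique formal map $\iota\colon I\to\fg_q$ with $\iota(0)=0$ and
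\[
\iota(y)=y+h\hm(\iota(y)).
\]
Put $Q_I(y)=-\partial y+\pi_I\hm(\iota(y))$. For a vector field $\zeta$ on $\fg_q$, let $\zeta_I$ be the first variation of $Q_I$ when $\hm$ is varied in the direction $\zeta$ in these two formulas.

\begin{lm}\label{lmHPL}
\begin{enumerate}
\item $Q_I$ is an $L_\infty$ structure, and $\iota$ is an $L_\infty$ morphism whose linear term is a chain homotopy equivalence.
\item $[Q,\zeta]_I=[Q_I,\zeta_I]$ and $(q\partial_qQ)_I=q\partial_qQ_I$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) Let $z=y+o$ with $y\in I$ and $o\in O$. If $hz=0$, then $o=h\partial o$, so $hQ(z)=-o+h\hm(z)$. The graph of $\iota$ is therefore cut out by the equations
\[
hz=0,\qquad hQ(z)=0 .
\]
Up to sign, the second function is the derivative of the first along $Q$. As $Q$ has square zero, it preserves these equations, so it is tangent to the graph. Its restriction, in the coordinate $y$, is $Q_I$. The claim about the linear term is the perturbation lemma \cite{Cr}, applied to the perturbation $\hm_1$ of $-\partial$.

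(2) Adjoin parameters $a$ and $da$, with all their products zero and with $a$ of the same parity as $\zeta$. Conjugating $d+Q$ by $1+a\zeta$ gives the square-zero vector field $d+Q\pm da\,\zeta\pm a[Q,\zeta]$. The argument of (1) applies to it. So $d+Q_I\pm da\,\zeta_I\pm a[Q,\zeta]_I$, with the same signs, has square zero. The coefficient of $da$ in its square gives the first identity. The second is the chain rule, since $h$ does not involve $q$.
\end{proof}

Let $\cR_+\subset\cR$ be the closed span of the monomials $T^Eq^N$ with $E\ge\hbar$ and $N>0$.

\begin{prp}\label{prpReduced}
The vector fields $Q_I-Q^0$ and $(\eta_v)_I$, for all $v$, have coefficients in $\cR_+$. Moreover,
\begin{equation}\label{eqKSI}
q\partial_qQ_I+[\eta_I,Q_I]=0 .
\end{equation}
\end{prp}
\begin{proof}
Iterating the equation for $\iota$ expands $Q_I+\partial$ as a convergent sum over trees, with $\hm$ at the vertices and $h$ on the interior edges. The same holds for $(\eta_v)_I$, with $\eta_v$ at exactly one vertex. The map $h$ does not change the orbit and vanishes on local orbits. So each term is a real multiple of $T^Eq^N$, where $E$ and $N=E^{\rel}$ are the energies of an excursion.

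The single curves in $W$ make up $Q^0+\partial$. They do not occur in $(\eta_v)_I$, because the marked point maps to $U$. Every other term lies in $\cR_+$, by Corollary \ref{cyDich}. Finally, \eqref{eqKSI} follows from \eqref{eqKS} and Lemma \ref{lmHPL}(2).
\end{proof}

\section{The Maurer--Cartan element}\label{secMC}

\subsection{Integration}\label{ssInt}
The set $\cR_+$ is an ideal in the ring $\Lambda_{\ge0}\oplus\cR_+$. We consider formal maps $I\to I$ with coefficients in this ring, and write $\equiv$ for congruence modulo $\cR_+$. On such maps put
\[
\nabla=q\partial_q+\eta_I .
\]
\begin{lm}\label{lmODE}
Let $\Xi^0$ have coefficients in $\Lambda_{\ge0}$, and let $\Xi'$ have coefficients in $\cR_+$. There is a unique $\Xi$ with $\Xi\equiv\Xi^0$ and $\nabla\Xi=\Xi'$.
\end{lm}
\begin{proof}
On $\cR_+$ the operator $q\partial_q$ is inverted by $T^Eq^N\mapsto N^{-1}T^Eq^N$, which preserves the $T$-adic valuation. The two conditions are equivalent to
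\[
\Xi=\Xi^0+(q\partial_q)^{-1}(\Xi'-\eta_I\Xi).
\]
The right side is a $T$-adic contraction, since $T^\hbar$ divides $\eta_I$.
\end{proof}

Let $\Phi$ be the solution of $\nabla\Phi=0$ with $\Phi\equiv\id$.

\begin{prp}\label{prpMain}
At $q=1$, the element $x=\Phi(0)$ is a Maurer--Cartan element in $T^\hbar\fg_{\hD}(K)$. The map $\Phi-x$ is an $L_\infty$ isomorphism from $(I,Q_I)$ to $\fg_{\hD}(K)^x$.
\end{prp}
\begin{proof}
The composite $Q^0\circ\Phi$ converges, since $T^\hbar$ divides $\Phi(0)$. It is killed by $\nabla$, by the chain rule and because $Q^0$ does not involve $q$. By \eqref{eqKSI}, $\nabla$ commutes with $Q_I$, so it also kills $Q_I\Phi$. Both maps are congruent to $Q^0$. Lemma \ref{lmODE} gives
\begin{equation}\label{eqConj}
Q_I\Phi=Q^0\circ\Phi .
\end{equation}
Set $q=1$. Since $Q_I(0)=0$, evaluating at the origin gives $Q^0(x)=0$. Equation \eqref{eqConj} then says that $\Phi-x$ is a morphism to the twist. It is the identity modulo $T^\hbar$, so it is invertible.
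\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Choose a system with a single colour $0$ and $K_0=D$. This fixes $\hbar$ and $x$.

Given $K_l\subset\dots\subset K_1\subset D$, let $H^c=H^0+P^c$. Here $P^c\ge0$ is supported in the interior of $W$, and its zero set meets $D$ in $K_c$. Condition (H2) persists. By Lemmas \ref{lmExist} and \ref{lmReg} the system extends to the colours $0,\dots,l$. Use the colour $0$ to define $\eta$.

The maps $Q$, $\eta$ and $h$ preserve the submodules given by the colours $0,\dots,c$. Hence so do $\iota$, $Q_I$, $\eta_I$ and $\Phi$. In particular $\Phi(0)$ is the element $x$ already chosen. By Lemma \ref{lmTel} these submodules are models for $K_c$. By Lemma \ref{lmHPL} and Proposition \ref{prpMain}, the restrictions of
\[
\Psi=\iota\circ(\Phi-x)^{-1}
\]
at $q=1$ satisfy (1) and (2).

In the graded case, give $q$ degree zero. The element $e_0V$ has degree one, so the $k$th components of $\eta$, $\eta_I$ and $\Phi$ have degree $2-2k$. This gives (3).\qed

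\begin{rem}\label{remQ}
To work over $\bQ$, take a rational cycle $V$ dual to a rational class $[\omega,\theta]+\sum a_j[\xi_j]$ with $\sum|a_j|\le\hbar$. By Proposition \ref{prpPos}(2),(4), every excursion has $N\ge E^{\rel}/2$. So Proposition \ref{prpReduced} still holds. All exponents of $q$ are rational, and the proof of Theorem \ref{thmA} is unchanged.
\end{rem}

\subsection{Proof of Theorem \ref{thmB}}\label{ssInv}
\begin{lm}\label{lmGauge}
In a system with colours $1$ and $2$, let $x_c$ be obtained from $\eta^c=\pm\eta_{e_cV_c}$, where $V_1$ and $V_2$ are two choices of cycle. Then $x_1$ and $x_2$ are gauge equivalent.
\end{lm}
\begin{proof}
By condition (2) on frames, $V_1-V_2$ bounds a generic chain $V_{12}$ in $U$. Let $\cV$ be spanned by these three chains. We have $\eta_{V_{12}}=0$. Indeed, forgetting the marked point of a rigid solution would give a solution of expected dimension $-1$. That is a trivial cylinder, and it misses $U$.

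For a suitable sign, $e_1V_1$ and $e_2V_2\pm V_{12}$ have the same differential. The complex $\cE\otimes\cV$ is acyclic, so their difference is a boundary. By Propositions \ref{prpRel} and \ref{prpReduced} and Lemma \ref{lmHPL},
\[
\eta^2_I-\eta^1_I=[Q_I,\zeta]
\]
for an odd vector field $\zeta$ on $I$ with coefficients in $\cR_+$.

Put $\nabla_\lambda=q\partial_q+\eta^1_I+\lambda[Q_I,\zeta]$. It commutes with $Q_I$, so \S\ref{ssInt} gives maps $\Phi_\lambda$ satisfying \eqref{eqConj}. Let $\Gamma_\lambda\equiv0$ solve $\nabla_\lambda\Gamma_\lambda=-\zeta\Phi_\lambda$. Both families are polynomial in $\lambda$ modulo each power of $T$. The two maps
\[
\partial_\lambda\Phi_\lambda\qquad\text{and}\qquad Q_I\Gamma_\lambda+DQ^0(\Phi_\lambda)\cdot\Gamma_\lambda
\]
are congruent to zero, and $\nabla_\lambda$ takes each of them to
\[
-Q_I\zeta\Phi_\lambda-\zeta(Q^0\circ\Phi_\lambda)=-[Q_I,\zeta]\Phi_\lambda .
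\]
They are equal by Lemma \ref{lmODE}. Evaluate at the origin and set $q=1$. The path $x(\lambda)=\Phi_\lambda(0)$ runs from $x_1$ to $x_2$ and satisfies $\dot x=\pm\ell_1^x(\Gamma_\lambda(0))$.
\end{proof}

Call two one-colour systems for $D$ \emph{linked} if they are the two colours of a larger system. By Lemmas \ref{lmTel} and \ref{lmGauge}, linked systems satisfy the conclusion of the theorem. So does a single set of Floer data regarded in two frames with the same local orbits. It remains to join any two systems by steps of these two kinds.

\emph{Fixed $W$ and $U$.} Let $H^1$ and $H^2$ be the Hamiltonians of the two systems. Put $H'=\lambda(H^1+H^2)$, with $\lambda>1$ generic. Then $H'\in H^i+\cC$, and (H2) holds for each pair $(H^i,H')$. So the $i$th system is linked to one with the same frame, with Hamiltonian $H'$, and with $\epsilon_0$ and all $\sigma$ as small as we please. If these are small enough, the two new systems are linked in the frame formed by $\cF_1\cup\cF_2$ and a generic path between the two almost complex structures.

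\emph{Changing $U$.} Suppose that $U'\subset U$ both belong to frames with the same $W$ and $\cF$. A system for $U$ with $V\subset U'$, and with small $\epsilon_0$ and $\sigma$, is also a system for $U'$. Given $(U_1,\cF_1)$ and $(U_2,\cF_2)$, let $U_i'$ be the complement of one very thin enlargement of $W$ and of very small balls around the remaining critical points of $\cF_i$. All the sets in the chain
\[
U_1\subset U_1'\supset U_1'\cap U_2'\subset U_2'\supset U_2
\]
belong to frames.

\emph{Changing $W$.} Given $W_1\subset W_2$, take $U$ as in a frame for $W_2$. Near the region between the two boundaries, choose $J$ of contact type, $H=A_H(r+1)$ and $p_w=0$. In Lemma \ref{lmReg}, use perturbations which vanish to infinite order along both boundaries. The result is a system for both domains, with the same local orbits.\qed

\subsection{Proof of Corollary \ref{corC}}
(1) An excursion contributing to $\eta_I(0)$ has no leaves. It therefore glues to a disc with boundary in $W$, which has positive relative area by Corollary \ref{cyDich}. By hypothesis there is no such disc, so $\eta_I(0)=0$. Evaluating $\nabla\Phi=0$ at the origin gives $q\partial_q\Phi(0)=0$. Hence $x=0$.

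(2) Fix $\beta'$ with $\beta(K)<\beta'<\hbar$. By \cite[Lemma 6.3]{G}, the intrinsic complex over the ground field retracts onto its cohomology, with a homotopy $k$ which lowers valuations by at most $\beta'$. Extend $k$ over the Novikov field. In degree two we have $\id=\ell_1k+k\ell_1$.

Let $x$ be a Maurer--Cartan element of degree two and valuation at least $\lambda>\beta'$. The Maurer--Cartan equation gives $\ell_1x=O(T^{2\lambda})$. So $z=kx$ satisfies
\[
z=O(T^{\lambda-\beta'}),\qquad\ell_1z=x+O(T^{2\lambda-\beta'}).
\]
The vector field $y\mapsto-\ell_1^y(z)$ is, up to sign, the bracket of $Q^0$ with a constant vector field. It therefore commutes with $Q^0$. Its time-one flow is the identity modulo $T^{\lambda-\beta'}$. The flow line through $x$ stays in valuation at least $\lambda$, and it ends at
\[
x-\ell_1z+O(T^{2\lambda-\beta'})=O(T^{2\lambda-\beta'}).
\]
Thus $\lambda-\beta'$ doubles. Start from $\lambda=\hbar$ and iterate. The composites of the flows converge to a formal automorphism which preserves $Q^0$ and takes $x$ to $0$. So $\fg_{\hD}(K)^x\cong\fg_{\hD}(K)$, and Theorem \ref{thmA} applies.\qed

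\end{document}
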